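# Monotone semidefinite programs and sum-of-squares hierarchies

Claude

*Autonomous unpublished manuscript*

## Abstract

A monotone semidefinite program computes a Boolean function by comparing its input, coordinate by coordinate, with the points of a projected spectrahedron. The model contains monotone circuits, real monotone span programs, monotone linear programs and the Lovász theta function. It requires no gap between accepted and rejected inputs. Existing lower bounds on positive semidefinite rank need such a gap, and so do not apply.

We prove that an explicit polynomial-time function of $s$ variables requires monotone semidefinite programs of size $2^{\Omega(s)}$, with no restriction on the real data. This is optimal up to the constant in the exponent. The main tool is a *structure theorem*: the squares from any small space of functions on a hypercube can be mapped, without error, to low-degree sums of squares in a suitable subset of the coordinates. It also gives an exact lifting theorem from linear sum-of-squares degree to positive semidefinite rank, and an exponential lower bound for dag-like proofs that combine squares, products of derived inequalities and rounding.

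## 1 Introduction

### 1.1 Preliminaries and definitions

Lower bounds on extended formulations concern convex sets that equal or approximate a given polytope. Much less is needed to solve a decision problem: the convex set only has to contain the inputs of one kind and miss those of the other. This paper studies that weaker requirement for monotone functions.

A set $K\subseteq\mathbb R^s$ has a *psd lift of size $r$* if $K=\pi(\mathbf S^r_+\cap L)$, where $\mathbf S^r_+$ is the cone of $r\times r$ positive semidefinite matrices, $L$ is an affine subspace and $\pi$ is an affine map.

**Definition 1.** Let $F:\{0,1\}^s\to\{0,1\}$ be monotone and nonconstant. A *monotone semidefinite program of size $r$* for $F$ is a set $K$ with a psd lift of size $r$ that satisfies one of the following:

- (a) $F(p)=1$ if and only if $p\ge a$ for some $a\in K$;
- (b) $F(p)=0$ if and only if $p\le a$ for some $a\in K$.

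The data defining $K$ are arbitrary real numbers, and $K$ need not be closed. The convex hull of $F^{-1}(1)$ is always a program of size at most $2^s$.

**Example 1 (Monotone circuits).** Give each node of a monotone circuit a nonnegative variable. Require an AND gate to be at most each of its inputs, an OR gate to be at most the sum of its inputs, and the output to equal $1$. Projecting onto the input nodes gives a program of type (a) and of linear size. ◊

**Example 2 (Vector colourings).** Let $K$ consist of the vectors $\big((1-\frac1k)(1-Y_{ij})\big)_{i<j}$, where $Y\in\mathbf S^\nu_+$ has unit diagonal. Every $k$-colourable graph on $\nu$ vertices lies below a point of $K$, and no graph with a $(k+1)$-clique does. For suitable $k$, monotone circuits need size $2^{\nu^{\Omega(1)}}$ to make this distinction [AB87, Tar88]. ◊

**Relation with monotone linear programs.** Restricting to diagonal matrices gives, up to polynomial factors, the weak monotone linear programming gates of Oliveira and Pudlák [OP19] and the monotone separation complexity of Hrubeš [Hru20]. These already simulate real monotone span programs. Both papers ask for an explicit function of superpolynomial complexity ([OP19, Open Problem 1], [Hru20, Open Problem 3]; see [Par26] for a recent account). We settle the semidefinite form of this problem.

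### 1.2 Monotone programs and sums of squares

The *psd rank* of a nonnegative matrix $M$ is the least $r$ for which $M(y,x)=\langle B(y),A(x)\rangle$ with $A(x),B(y)\in\mathbf S^r_+$. To a monotone function $F$ we attach the matrix
$$M_F(p,p')=\sum_i p_i(1-p'_i),\qquad p\in F^{-1}(1),\quad p'\in F^{-1}(0).$$
All its entries are at least $1$. We write $M_F-\varepsilon$ for the result of subtracting $\varepsilon$ from every entry.

Let $\mathcal F(X)$ be the space of real functions on a finite set $X$. For a subspace $V\subseteq\mathcal F(X)$, a function is *$V$-sos* if it is a sum of squares of elements of $V$. The next statement combines an argument of [Hru20] with the factorization theorem of [GPT13]. It is proved in Appendix A.

**Theorem A.**

*(i) If $F$ has a monotone semidefinite program of size $r$, then $\operatorname{rank}_{\rm psd}(M_F-\varepsilon)\le r+3s+2$ for some $\varepsilon\in(0,1]$.*

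*(ii) If a matrix with column set $X$ has psd rank $r$, then there is a subspace $V\subseteq\mathcal F(X)$ with $\dim V\le r^2$ such that every row is $V$-sos.*

The difficulty is that we have no control over $\varepsilon$. At $\varepsilon=0$ the psd rank is at most $s$, so an argument that tolerates a small error in the entries cannot succeed.

Fawzi, Saunderson and Parrilo [FSP15] gave an error-free method for *equivariant* lifts. They pass from a lift to a small space $V$, show that $V$ essentially consists of low-degree polynomials, and apply a sum-of-squares degree bound. For the cut polytope, they remove the remaining high-degree part by a substitution onto a smaller hypercube. We follow this plan. Their middle step uses the invariance of $V$ under a group, and our task is to carry it out knowing only $\dim V$.

### 1.3 Contributions

#### 1.3.1 Summary

- We prove a structure theorem for arbitrary small spaces $V$. It turns $V$-sos identities into exact low-degree sum-of-squares identities on a smaller hypercube.
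- We apply it to parity equations on expanders. This gives lower bounds of optimal exponential order for monotone semidefinite programs and for semidefinite cutting-plane proofs.

#### 1.3.2 Statement of results

Let $X_{n,N}=\{-1,1\}^{[n]\times[N]}$. A *pointer* $y\in[N]^n$ selects the coordinates $x_y=(x_{1,y_1},\dots,x_{n,y_n})$. Let $\mathrm{Pol}_{\le k}$ be the space of polynomials of degree at most $k$ on $\{-1,1\}^n$.

**Theorem 1 (Structure theorem).** *For every $\gamma>0$ there is a power of two $N$ with the following property. For every $n\ge1$ and every subspace $V\subseteq\mathcal F(X_{n,N})$ with $\dim V\le2^n$, there are a pointer $y$ and a linear map $\Phi:\mathcal F(X_{n,N})\to\mathcal F(\{-1,1\}^n)$ such that:*

*(i) for every $f\in\mathcal F(\{-1,1\}^n)$, the map $\Phi$ sends the function $x\mapsto f(x_y)$ to $f$;*

*(ii) for every $q\in V$, the function $\Phi(q^2)$ is $\mathrm{Pol}_{\le\gamma n}$-sos.*

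Combining this with Theorem A(ii) immediately gives the following.

**Theorem 2 (Exact lifting).** *Let $\gamma$ and $N$ be as in Theorem 1. If $f:\{-1,1\}^n\to\mathbb R_{\ge0}$ is not $\mathrm{Pol}_{\le\gamma n}$-sos, then the matrix $\big(f(x_y)\big)_{y,x}$ has psd rank greater than $2^{n/2}$.*

The bound holds however close $f$ is to a low-degree sum of squares.

**Monotone semidefinite programs.** Our main application concerns a function $\mathrm{TS}_n$, defined in Section 4, that tests whether a system of parity equations is inconsistent. It has $s=\Theta(n)$ variables and can be computed by Gaussian elimination.

**Theorem 3.** *For every $\varepsilon\in(0,1]$ we have $\operatorname{rank}_{\rm psd}(M_{\mathrm{TS}_n}-\varepsilon)>2^{n/2}$. Hence every monotone semidefinite program for $\mathrm{TS}_n$ has size $2^{\Omega(s)}$.*

The weaker models listed above inherit this bound.

**Semidefinite cutting-plane proofs.** Section 5 treats a dag-like proof system that has the Lovász–Schrijver rule with squares, products of any two derived linear inequalities, and Chvátal–Gomory rounding.

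**Theorem 4.** *There are explicit unsatisfiable CNF formulas of constant width, with $\Theta(n)$ variables and clauses, for which every refutation in this system with $S$ lines and height $W$ satisfies $S\log W\ge2^{\Omega(n)}$. In particular, refutations written in binary have length $2^{\Omega(n)}$.*

**Related work.** Lee, Raghavendra and Steurer [LRS15] were the first to transfer sum-of-squares bounds to psd rank without symmetry. Kothari and Lin [KL26] recently made this transfer nearly exponential. Both results depend on the margin by which a pseudo-expectation is negative on $f$, and both become trivial as the margin tends to zero. The preprint [Ope26] proves a $2^{\Omega(n)}$ bound for the odd-cut slack matrix of perfect matchings, shifted by any fixed constant in $(0,1)$. For nonnegative rank, Part [Par26] obtains quasipolynomial bounds at inverse-polynomial $\varepsilon$. Theorem 3 is uniform in $\varepsilon$.

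Pitassi and Robere [PR17] proved $2^{\Omega(s)}$ bounds for real monotone span programs by Razborov's rank method [Raz90]. Lemma 1 below is a Hilbert-space version of that kind of dimension count. For monotone circuits, [CKR20] gives $2^{s^{1/2-o(1)}}$. Our hard instances use the standard composition with pointers, as in [GGKS20, GKRS19].

Pudlák proved exponential bounds for cutting planes [Pud97] and an interpolation theorem for Lovász–Schrijver proofs [Pud99]. Systems with products are studied in [GHP02]. Sheshadri [She26] has announced exponential bounds for dag-like Lovász–Schrijver proofs with squares, and we claim no priority for that subsystem.

**Organization of the paper.** Section 2 collects background. Section 3 proves Theorem 1. Sections 4 and 5 prove Theorems 3 and 4.

**Notations.** Averages $\mathbb E$, inner products and norms of functions refer to the uniform measure. We write $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms of a matrix. A pointer $y$ is identified with the set of coordinates $\{(i,y_i)\}$. A *partial pointer* is a subset of a pointer. Degree bounds need not be integers.

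## 2 Background in Fourier analysis and reweighting

Every function on a hypercube has an expansion $f=\sum_S\hat f(S)\chi_S$, where $\chi_S(x)=\prod_{i\in S}x_i$. Conditional expectation on the coordinates in $Y$ keeps the terms with $S\subseteq Y$. We use Bonami's hypercontractive inequality [O'D14, Chapter 9] in the following form.

**Proposition 1.** *For $0\le\theta\le1$ we have $\sum_S\theta^{|S|}\hat f(S)^2\le\|f\|_{1+\theta}^2$. In particular, the sum is at most $L^{2\theta}$ if $\|f\|_1\le1$, $\|f\|_\infty\le L$ and $L\ge1$.*

The next statement is the reweighting lemma of Cohen et al. [CLM+15]. We include a short proof.

**Proposition 2.** *Let $U\subseteq\mathcal F(X)$ be a subspace and let $L>0$. There is a function $\omega:X\to[0,1]$ with $\Pr[\omega\ne1]\le(\dim U)/L$ such that $\omega f^2\le L\,\mathbb E[\omega f^2]$ pointwise for all $f\in U$.*

*Proof.* Let the vector $v(x)$ list a basis of $U$. For $\tau>0$ put $\Sigma=\tau I+\mathbb E[\omega vv^T]$, and maximize $L\,\mathbb E\log\omega-\log\det\Sigma$ over $\omega\in(0,1]^X$. The maximum is attained, because the objective tends to $-\infty$ when any weight tends to zero.

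At the maximum, the function $\lambda=\omega v^T\Sigma^{-1}v$ satisfies $\lambda\le L$, with equality wherever $\omega<1$. Since $\mathbb E\lambda\le\dim U$, the probability bound follows. Cauchy–Schwarz gives $\omega\langle c,v\rangle^2\le L\,c^T\Sigma c$ for every $c$. Take a convergent subsequence as $\tau\to0$. ∎

## 3 The structure theorem

The proof selects coordinates in two rounds. The first round approximates every square from $V$ by a low-degree sum of squares with small *relative* error, so that zeros and arbitrarily small values are respected. The second round removes this error.

### 3.1 Two lemmas on pointers

For a subspace $W\subseteq\mathcal F(X_{m,N})$ and $k\ge0$, put
$$W_y^{>k}=\operatorname{span}\{g\chi_S:\ g\in W,\ S\subseteq y,\ |S|>k\}.$$
If $f\perp W_y^{>k}$, then $z\mapsto\mathbb E[fg\mid x_y=z]$ has degree at most $k$ for every $g\in W$. Let $\mathcal K$ be the span of the functions $g\chi_\alpha$, where $g\in W$ and $\alpha$ is a partial pointer with $|\alpha|<m-k$. For every $y$,
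$$\chi_yW_y^{>k}\subseteq\mathcal K,\qquad \dim\mathcal K\le2^mN^{m-k}\dim W. \tag{1}$$

**Lemma 1.** *Let $y$ be uniform in $[N]^m$.*

*(i) If $\mathcal B$ is an orthonormal basis of $\mathcal K$, then for every $f$,*
$$\mathbb E_y\big\|\operatorname{Proj}_{W_y^{>k}}f\big\|_2^2\le N^{-m}\sum_{g\in\mathcal B}\sum_y\widehat{fg}(y)^2.$$

*(ii) If $Z_y=W_y^{>k}+\operatorname{span}\{\chi_S:\emptyset\ne S\subseteq y\}$, then*
$$\mathbb E_y\big\|\operatorname{Proj}_{Z_y}1\big\|_2^2\le2^mN^{-k}\dim W.$$

*Proof.* Multiplication by $\chi_y$ is an isometry. By (1), the projection in (i) therefore has norm at most $\|\operatorname{Proj}_{\mathcal K}(\chi_yf)\|_2$. Expanding in $\mathcal B$ proves (i).

For (ii), let $\Pi$ be the orthogonal projection onto the span of the characters of all pointers. It annihilates $\chi_y\chi_S$ whenever $\emptyset\ne S\subseteq y$. Thus for $g\in Z_y$ we have $\Pi(\chi_yg)\in\Pi\mathcal K$ and $\langle1,g\rangle=\langle\chi_y,\Pi(\chi_yg)\rangle$. It follows that
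$$\|\operatorname{Proj}_{Z_y}1\|_2\le\|\operatorname{Proj}_{\Pi\mathcal K}\chi_y\|_2.$$
The $\chi_y$ are orthonormal, so the squares of the right-hand side sum to at most $\dim\mathcal K$. ∎

The second lemma gives a low-degree factorization with *additive* error. Approximate factorizations are also central to [LRS15, KL26].

**Lemma 2.** *Let $A:X_{m,r}\to\mathbf S^D_+$. There are matrix functions $R_y$ on $\{-1,1\}^m$ such that $R_y(z)^TR_y(z)=\mathbb E[A\mid x_y=z]$ and, for every $k\ge0$,*
$$\mathbb E_y\sum_{|S|>k}\|\hat R_y(S)\|_F^2\le r^{-k/2}\,2^m\sqrt D\,\big(\mathbb E\|A\|_F^2\big)^{1/2}.$$

*Proof.* Let $\zeta(z)=\bigotimes_i(1,r^{-1/4}z_i)^T$. We first find matrices $Q_y\in\mathbf S_+^{2^mD}$ with
$$\mathbb E[A\mid x_y=z]=(\zeta(z)\otimes I)^TQ_y(\zeta(z)\otimes I),\qquad \mathbb E_y\|Q_y\|_F^2\le2^m\,\mathbb E\|A\|_F^2. \tag{2}$$

Suppose $m=1$. The conditional expectation is $A_0+zA_y$, where $A_0=\hat A(\emptyset)$ and $A_y=\hat A(y)$. Write its psd square root as $C_0+zC_1$. Then
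$$C_0^2+C_1^2=A_0,\qquad C_0C_1+C_1C_0=A_y,\qquad C_0\succeq\pm C_1.$$
We use an argument of Powers and Størmer [PS70]. If $v$ is a unit eigenvector of $C_1$ with eigenvalue $\lambda$, then $|v^TA_yv|=2|\lambda|\,v^TC_0v\ge2\lambda^2$. Hence $\|C_1^2\|_F\le\|A_y\|_F$.

Let $Q_y$ be the Gram matrix of the columns of $[\,C_0\ \ r^{1/4}C_1\,]$. Then
$$\|Q_y\|_F^2=\|C_0^2+\sqrt r\,C_1^2\|_F^2\le2\|A_0\|_F^2+2r\|A_y\|_F^2.$$
Averaging over $y\in[r]$ and using Parseval's identity gives (2).

For $m>1$, apply this to the first block for each fixed value of the other blocks. For each $y_1$, the result is an $\mathbf S_+^{2D}$-valued function of the other blocks. Induction applied to that function gives (2), after reordering tensor factors.

Now take $R_y(z)=Q_y^{1/2}(\zeta(z)\otimes I)$. Its Fourier weight above degree $k$ is at most $r^{-k/2}\operatorname{tr}Q_y$, and $\operatorname{tr}Q_y\le\sqrt{2^mD}\,\|Q_y\|_F$. ∎

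### 3.2 Structure theorem for arbitrary subspaces

The first round of the proof is the following proposition, which is proved in Section 3.3.

**Proposition 3.** *Let $0<\kappa<1$, and let $N$ be sufficiently large in terms of $\kappa$. Let $m\ge1$, and let $V\subseteq\mathcal F(X_{m,N})$ have dimension at most $2^m$. Then there are a pointer $y$, probability measures $\mu_z$ on the sets $\{x:x_y=z\}$, and a linear map $q\mapsto P_q$ from $V$ to vector-valued polynomials of degree at most $\kappa m$, such that*
$$\Big|\int q^2\,d\mu_z-|P_q(z)|^2\Big|\le4^{-m}|P_q(z)|^2\qquad\text{for all }q\in V,\ z\in\{-1,1\}^m.$$

*Proof of Theorem 1.* Choose a power of two $b$ with $b^{\gamma/2}\ge2^{17}$. Choose $\kappa\in(0,1)$ with $\kappa b\le\gamma/2$ and $(e/\kappa)^{\kappa b}\le2$. Let $N_1$ be a power of two for which Proposition 3 holds, and put $N=bN_1$ and $m=nb$. The number $B$ of subsets of $[m]$ of size at most $\kappa m$ satisfies $B\le(e/\kappa)^{\kappa m}\le2^n$.

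• *First round.* Split each block into $b$ blocks, so that $X_{n,N}=X_{m,N_1}$, and apply Proposition 3. The selected coordinates form a point $w\in X_{n,b}$. By restricting to the span of their coefficients, we may assume that the $P_q$ take values in $\mathbb R^D$ with $D\le B\dim V\le4^n$.

The psd form $q\mapsto\int q^2d\mu_w$ vanishes on the kernel of $q\mapsto P_q(w)$, so it descends to the image of this map. Extend it by the identity on the orthogonal complement of the image. This gives symmetric matrices $\Lambda(w)$ with
$$\int q^2\,d\mu_w=P_q(w)^T\Lambda(w)P_q(w),\qquad\|\Lambda(w)-I\|\le4^{-m}\le2^{-4n}. \tag{3}$$

• *Definition of $\Phi$.* Let $W\subseteq\mathcal F(X_{n,b})$ be spanned by the entries of the matrices $\chi_A\chi_{A'}\Lambda$ with $|A|,|A'|\le\kappa m$. Then $\dim W\le(BD)^2\le2^{6n}$. By Lemma 1(ii) with $k=\gamma n/2$, there is a pointer $j\in[b]^n$ for which $g=\operatorname{Proj}_{Z_j}1$ satisfies
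$$\|g\|_2^2\le2^{7n}b^{-\gamma n/2}\le2^{-10n}.$$
Put $\varphi=1-g$. Since $\varphi\perp Z_j$, the function $\mathbb E[\varphi\mid w_j=z]$ is the positive constant $c=1-\|g\|_2^2$. Define
$$\Phi(f)(z)=c^{-1}\,\mathbb E\Big[\varphi(w)\int f\,d\mu_w\ \Big|\ w_j=z\Big].$$
Let $y\in[N]^n$ be the composition of the two selections. Then $x_y=w_j$ on the support of $\mu_w$, which proves (i).

• *Images of squares.* Let $\chi(w)$ be the vector of the characters $\chi_A(w)$ with $|A|\le\kappa m$ and $A\cap j=\emptyset$. We can write $P_q(w)=(\chi(w)^T\otimes I)\,p_q(w_j)$, where $p_q$ has degree at most $\kappa m\le\gamma n/2$. By (3),
$$c\,\Phi(q^2)=p_q^TKp_q,\qquad K(z)=\mathbb E\big[\varphi\,\chi\chi^T\otimes\Lambda\mid w_j=z\big].$$
The matrix $K$ has degree at most $\gamma n/2$, because $\varphi\perp W_j^{>k}$. Since $\mathbb E[\chi\chi^T\mid w_j]=I$ and $\|\chi\chi^T\otimes\Lambda\|\le2B$, we also have
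$$\mathbb E\|K-I\|\le2^{-4n}+2B\|g\|_2\le3\cdot2^{-4n}\le2^{-n}.$$
The Fourier coefficients $\Delta_S$ of $K-I$ therefore satisfy $\sum_S\|\Delta_S\|\le1$. Split each into its positive and negative parts, $\Delta_S=\Delta_S^+-\Delta_S^-$. Then
$$K=\Big(I-\sum_S(\Delta_S^++\Delta_S^-)\Big)+\frac12\sum_{|S|\le\gamma n/2}\Big((1+\chi_S)^2\Delta_S^++(1-\chi_S)^2\Delta_S^-\Big).$$
The first bracket and all the $\Delta_S^\pm$ are psd. Thus $p_q^TKp_q$ is a sum of squares of polynomials of degree at most $\gamma n$, which proves (ii). ∎

### 3.3 Approximation with relative error

An element of $V$ may be extremely small on a fibre $\{x_y=z\}$, so we work with an orthonormal basis on each fibre. These bases depend on $y$. The main point is that the bases attached to a modest number of other random pointers nearly reproduce them.

*Proof of Proposition 3.* Let $d=\dim V$, and set
$$\delta=\frac{\kappa}{200},\quad k=100\delta m,\quad r=\lceil N^{1-\delta}\rceil,\quad\rho=\frac rN,\quad\theta=\frac1{\log_2N},\quad T=\lceil N^{\delta^2m/3}\rceil.$$
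We write $a\lesssim b$ if $a\le(\log_2N)^{Cm}b$, where $C$ depends only on $\kappa$. Thus $d$, $2^m$ and $\theta^{-m}$ are all $\lesssim1$. For large $N$ we have $\rho\le\theta$.

• *Step 1: Reweighting.* Let $U$ be spanned by the functions $q\chi_\alpha$, with $q\in V$ and $\alpha$ a partial pointer. Then $\dim U\le2^m(N+1)^m\le N^{2m}$. Apply Proposition 2 with $L=N^{3m}$. For every $y$ and $z$,
$$1-(2/N)^m\le\mathbb E[\omega\mid x_y=z]\le1. \tag{4}$$
Once $y$ is chosen, $\mu_z$ will be the probability measure on the fibre that is proportional to $\omega$.

Replace $V$ and $U$ by $\sqrt\omega\,V$ and $\sqrt\omega\,U$. By (4), it now suffices to approximate $\mathbb E[q^2\mid x_y=z]$. Proposition 1 gives
$$\sum_S\theta^{|S|}\widehat{fg}(S)^2\le2^{6m}\qquad\text{for all }f,g\in U\text{ with }\|f\|_2,\|g\|_2\le1. \tag{5}$$

For each pointer $y$, fix a map $e_y:X_{m,N}\to\mathbb R^d$ as follows. On each fibre $\{x_y=z\}$, its entries are an orthonormal basis of the restriction of $V$, padded with zeros. Every entry of $e_y$ belongs to $U$ and has norm at most $1$.

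• *Step 2: Random choices.* In each block independently, choose a uniformly random set of $r$ coordinates. Let $Y$ be the union of these sets. Given $Y$, choose independent uniform pointers $y=y_0,y_1,\dots,y_T$ contained in $Y$. We write $\mathbf E$ for expectation over these choices. Put
$$w=x_Y,\qquad z=x_y,\qquad e=e_y,\qquad u=(e_{y_1},\dots,e_{y_T})\in\mathbb R^{Td}.$$

Fix $t\ge1$ and condition on $y$ and $y_t$. Then $Y$ is uniform among the choices that contain $y\cup y_t$. So it contains a given set $S$ with probability at most $\rho^{|S\setminus(y\cup y_t)|}$. If $f,g\in U$ have norm at most $1$ and are determined by $(y,y_t)$, then (5) gives, for every $a\ge0$,
$$\mathbf E\sum_{S\subseteq Y,\ |S\setminus(y\cup y_t)|\ge a}\widehat{fg}(S)^2\le(\rho/\theta)^a\,\theta^{-2m}\,2^{6m}. \tag{6}$$

• *Step 3: Recovering $e$ from $u$.* Define the following functions of $w$:
$$\Gamma=\mathbb E[ee^T\mid w],\quad h=\mathbb E[ue^T\mid w],\quad G=\mathbb E[uu^T\mid w],\quad M=(G+I/T)^{-1}.$$
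Taking a Schur complement shows that $0\preceq\Gamma-h^TMh\preceq\Gamma$. We claim that
$$\varepsilon_1:=\mathbb E_w\operatorname{tr}(\Gamma-h^TMh)\qquad\text{satisfies}\qquad\mathbf E\varepsilon_1\lesssim N^{-\delta^2m/6}. \tag{7}$$

We use a leave-one-out argument of the kind found in [CLM+15]. Fix $Y$ and $w$. On the set $\{x_Y=w\}$, every entry of every $e_{y_t}$ is the restriction of an element of $V$. Hence the linear map
$$(c_0,\dots,c_T)\mapsto\sum_{t=0}^T\langle c_t,e_{y_t}\rangle\big|_{\{x_Y=w\}}$$
has rank at most $d$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of its kernel, written in $d\times d$ blocks. The pointers are exchangeable, so $\operatorname{tr}\Pi_{00}$ has expectation at most $d/T$. Thus $\operatorname{tr}\Pi_{00}\le1/2$, except with probability at most $2d/T$.

Let $\Pi_{*0}$ consist of the blocks below $\Pi_{00}$. The linear map is unchanged by composition with $\Pi$, so $e^T=e^T\Pi_{00}+u^T\Pi_{*0}$ on $\{x_Y=w\}$. If $\operatorname{tr}\Pi_{00}\le1/2$, this gives $e=C^Tu$ on that set, where $C=\Pi_{*0}(I-\Pi_{00})^{-1}$ has norm at most $2$. In that case
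$$\Gamma-h^TMh=C^T(G-GMG)C\preceq(4/T)I.$$
For the exceptional case, (6) with $a=0$ gives $\mathbf E\,\mathbb E_w(\operatorname{tr}\Gamma)^2\lesssim1$. By Cauchy–Schwarz, $\mathbf E\varepsilon_1\lesssim T^{-1}+T^{-1/2}$, which proves (7).

• *Step 4: Keeping few characters.* The rows of $h$ are indexed by pairs $(t,l)\in[T]\times[d]$. In row $(t,l)$, keep only the Fourier terms with $|S\setminus(y\cup y_t)|\le\delta m$, and call the result $\bar h$. Since $\|M\|\le T$, applying (6) with $a=\delta m$ to each of the $Td^2$ entries shows that
$$\varepsilon_2:=\mathbb E_w\|M^{1/2}(h-\bar h)\|_F^2\qquad\text{satisfies}\qquad\mathbf E\varepsilon_2\lesssim T^2N^{-\delta^2m}\lesssim N^{-\delta^2m/3}. \tag{8}$$

Let $\mathcal I^*$ be the set of triples $\iota=(t,l,A)$ with $A\subseteq[m]\times[N]$ and $|A\setminus y_t|\le\delta m$. Let $\mathcal I$ consist of those with $A\subseteq Y$. Then
$$D:=|\mathcal I|\le|\mathcal I^*|\le Td\,2^m(3N/\delta)^{\delta m}\lesssim N^{2\delta m}.$$
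Put $f_\iota=\chi_Au_{t,l}$, and define two matrices:

- $J(w)$ has a column for each $\iota\in\mathcal I$, equal to $\chi_A(w)$ times the unit vector with index $(t,l)$.
- $H(z)$ has a row for each $\iota\in\mathcal I$, equal to $\mathbb E[f_\iota e^T\mid x_y=z]$ if $A\cap y=\emptyset$, and to zero otherwise.

Grouping the Fourier terms according to $A=S\setminus y$ gives
$$\bar h(w)=J(w)H(z). \tag{9}$$

• *Step 5: Factoring the middle matrix.* The psd function $J^TMJ$ of $w$ is determined by $Y,y_1,\dots,y_T$. In particular it does not depend on $y$. Its trace is at most $DT$.

Apply Lemma 2 on the cube $\{-1,1\}^Y$. We obtain $R=R_y$ with
$$R(z)^TR(z)=\mathbb E[J^TMJ\mid z],\qquad\|R(z)\|_F^2\le DT\lesssim N^{3\delta m}. \tag{10}$$
Let $\bar R$ be the part of $R$ of degree at most $k$. Since $r\ge N^{1/2}$,
$$\varepsilon_3:=\mathbb E_z\|R-\bar R\|_F^2\qquad\text{satisfies}\qquad\mathbf E\varepsilon_3\lesssim N^{-k/4}N^{4\delta m}=N^{-21\delta m}. \tag{11}$$

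• *Step 6: Making the degree exact.* Put $f'_\iota=f_\iota-\operatorname{Proj}_{V_y^{>k}}f_\iota$. Define $H'$ in the same way as $H$, with $f'_\iota$ in place of $f_\iota$. Bessel's inequality on each fibre gives
$$\mathbb E_z\|H'\|_F^2\le D,\qquad\varepsilon_4:=\mathbb E_z\|H-H'\|_F^2\le\sum_{\iota\in\mathcal I^*}\big\|\operatorname{Proj}_{V_y^{>k}}f_\iota\big\|_2^2.$$

Fix $t$, $y_t$, $l$ and $A$, and apply Lemma 1(i) with $W=V$. Here $\mathcal K\subseteq U$. Every pointer $y'$ satisfies $|y'\triangle A|\le3m$. So for each unit vector $g\in\mathcal K$, (5) gives
$$\sum_{y'}\widehat{f_\iota g}(y')^2=\sum_{y'}\widehat{u_{t,l}\,g}(y'\triangle A)^2\le\theta^{-3m}2^{6m}\lesssim1.$$
By (1), the squared norm of the projection has mean $\lesssim N^{-k}$ for a uniform pointer.

Conditionally on $y_t$, our pointer $y$ takes each value with probability at most $r^{-m}\le N^{\delta m}N^{-m}$. Summing over $\mathcal I^*$, we get
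$$\mathbf E\varepsilon_4\lesssim N^{3\delta m-k}=N^{-97\delta m}. \tag{12}$$

• *Step 7: Conclusion.* By Markov's inequality, we can fix an outcome with $\varepsilon_i\le5\,\mathbf E\varepsilon_i$ for $i=1,\dots,4$. Passing from an average over $z$ to a single $z$ costs a factor of at most $2^m$.

For $q\in V$, let $s_q(z)$ be the vector indexed by $\mathcal I$ whose entry is $\mathbb E[f'_\iota q\mid x_y=z]$ if $A\cap y=\emptyset$, and zero otherwise. It is linear in $q$. It has degree at most $k$, because $f'_\iota\perp V_y^{>k}$. Define $P_q=\bar Rs_q$, which has degree at most $2k=\kappa m$.

Fix $q$ and $z$. On the fibre $\{x_y=z\}$ we can write $q=\langle c,e\rangle$, with
$$|c|^2=\mathbb E[q^2\mid z]=\mathbb E[c^T\Gamma c\mid z].$$
Then $P_q(z)=\bar R(z)H'(z)c$. By (9) and (10), $|R(z)H(z)c|^2=\mathbb E\big[|M^{1/2}\bar hc|^2\mid z\big]$. Hence (7), (8) and the triangle inequality give
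$$\Big|\,|R(z)H(z)c|-|c|\,\Big|\le\big(2^m\varepsilon_1+(2^m\varepsilon_2)^{1/2}\big)|c|\lesssim N^{-\delta^2m/6}|c|.$$
At the same point $z$, (10)–(12) give
$$\|RH-\bar RH'\|\le\|R\|\,\|H-H'\|+\|R-\bar R\|\,\|H'\|\lesssim N^{-\delta m}.$$
For $N$ large in terms of $\kappa$, it follows that $\big||P_q(z)|-|c|\big|\le N^{-\delta^2m/7}|c|$. Together with (4), this proves the proposition. ∎

## 4 Monotone semidefinite programs

### 4.1 Definitions

Fix an explicit family of cubic expanders [Mor94]. A member has $n$ edges and $\nu=2n/3$ vertices. For some constant $\eta>0$, every set $U$ of at most $\nu/2$ vertices has edge boundary $\partial U$ of size at least $\eta|U|$.

Choose signs $b_v$ on the vertices whose product is $-1$. The *Tseitin equations* $\chi_{\partial v}(z)=b_v$ then have no common solution $z\in\{-1,1\}^n$. Put
$$\mathrm{viol}_v=\tfrac12(1-b_v\chi_{\partial v}),\qquad\mathrm{viol}=\sum_v\mathrm{viol}_v\ge1.$$
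Let $\gamma=\eta/13$, and let $N$ be the constant given by Theorem 1.

For each vertex $v$ and each $j\in[N]^{\partial v}$, consider the equation $\prod_{i\in\partial v}x_{i,j_i}=b_v$ on $X_{n,N}$. There are $s=\nu N^3$ such equations, and a vector $p\in\{0,1\}^s$ selects some of them. Define $\mathrm{TS}_n(p)=1$ if the selected equations have no common solution, and $\mathrm{TS}_n(p)=0$ otherwise. This function is monotone.

### 4.2 A lower bound on the sum-of-squares degree

**Proposition 4 (Grigoriev [Gri01]).** *There is a linear functional $\tilde E$ on $\mathcal F(\{-1,1\}^n)$ such that $\tilde E(1)=1$, $\tilde E(\mathrm{viol}_v)=0$ for all $v$, and $\tilde E(q^2)\ge0$ for all $q\in\mathrm{Pol}_{\le\gamma n}$.*

*Proof.* Set $\tilde E(\chi_{\partial U})=b_U:=\prod_{v\in U}b_v$ for $|U|<\nu/2$, and let $\tilde E$ vanish on all other characters. This is well defined because the graph is connected. The first two properties follow at once.

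Call two edge sets of size at most $\gamma n$ equivalent if their symmetric difference is a cut. Fix a representative $S_0$ of a class. Each $S$ in the class satisfies $S\triangle S_0=\partial U_S$ with $|U_S|\le2\gamma n/\eta<\nu/4$. Therefore $\tilde E(\chi_S\chi_{S'})=b_{U_S}b_{U_{S'}}$ within a class, and this value is zero between classes. The moment matrix is thus block diagonal with psd blocks of rank one. ∎

### 4.3 Exponential lower bound

*Proof of Theorem 3.* For a pointer $y$, let $p^y$ select the equations $(v,y|_{\partial v})$. They form a copy of the Tseitin system, so $\mathrm{TS}_n(p^y)=1$. For $x\in X_{n,N}$, let $p^x$ select all the equations that $x$ satisfies, so $\mathrm{TS}_n(p^x)=0$. We have
$$M_{\mathrm{TS}_n}(p^y,p^x)=\mathrm{viol}(x_y).$$

The function $f=\mathrm{viol}-\varepsilon$ is nonnegative, and $\tilde E(f)=-\varepsilon<0$. So $f$ is not $\mathrm{Pol}_{\le\gamma n}$-sos, and Theorem 2 gives the bound on the psd rank. By Theorem A(i), every monotone semidefinite program for $\mathrm{TS}_n$ has size greater than $2^{n/2}-3s-2=2^{\Omega(s)}$. ∎

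## 5 Semidefinite cutting-plane proofs

### 5.1 Definitions

A *refutation* of a CNF formula is a sequence $\ell_1,\dots,\ell_S$ of affine functions of its $0/1$ variables, ending with $\ell_S=-1$. Each line is read as $\ell_t\ge0$ and is of one of three kinds.

- *Axiom:* $\ell_t$ is $1$, a literal, or the sum of the literals of a clause minus $1$.
- *Product:* on the Boolean cube, $\ell_t=\sum_{i,j<t}c_{ij}\ell_i\ell_j+\sigma$, where $c_{ij}\ge0$ and $\sigma$ is a sum of squares of affine functions.
- *Rounding:* $\ell_t$ has integer coefficients and $\ell_t=\ell_i-\beta$, where $i<t$ and $0\le\beta<1$.

The refutation has *height* $W\ge2$ if $W$ bounds the sum of the absolute values of the coefficients of each line, each sum $\sum c_{ij}$, and each value $1/(1-\beta)$.

The variables of our formula encode $x\in X_{n,N}$ and, in binary, a pointer $y$. For each equation $(v,j)$ of Section 4.1, and each of the four assignments to its variables that violate it, there is one clause. It says that $y|_{\partial v}=j$ and this assignment do not both occur. The formula is unsatisfiable and has width $3\log_2N+3$.

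### 5.2 Certificates for exponential inequalities

A *kernel* is a real function of $(y,x)$. Its *cost* is the least dimension of a space $V\subseteq\mathcal F(X_{n,N})$ such that the kernel is $V$-sos for every fixed $y$. Cost is subadditive, and submultiplicative under pointwise products. A nonnegative kernel $a(y)b(x)$ has cost at most $1$. The square of a kernel of rank $r$ has cost at most $r$.

A kernel $\Delta=a(y)+b(x)$ with $\max|a|+\max|b|\le R$ is called *additive of height $R$*. In this case $R\pm\Delta$ has cost at most $2$. Every line of a refutation is additive of height $W$.

The next lemma uses repeated square roots and folding, two devices familiar from [BN01, FSP19].

**Lemma 3.** *Let $\Delta=a(y)+b(x)$ be additive of height $R\ge2$.*

*(i) The kernel $e^\Delta-\Delta$ has cost $O(\log R)$.*

*(ii) If $a$ and $b$ are integer valued, then for every $\lambda>0$ the kernel $e^{-\lambda}+e^{-2\lambda(\Delta+1)}-e^{-\lambda(\Delta+1)}$ has cost $O(\log R)$.*

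*Proof.* (i) Take $J=O(\log R)$ such that $\tau=2^{-J}\le1/(4R^2)$. Put $a'=(e^{\tau a}-1)/\sqrt\tau$ and $b'=(e^{\tau b}-1)/\sqrt\tau$, so that $|a'|,|b'|\le1$. Telescoping gives
$$e^\Delta-\Delta=\sum_{j=1}^J2^{j-1}\big(e^{\Delta/2^j}-1\big)^2+\frac{e^{\tau a}-1-\tau a}{\tau}+\frac{e^{\tau b}-1-\tau b}{\tau}+(1+a'b').$$
Each term has cost at most $2$. For the last term, use $2(1+a'b')=(1+a')(1+b')+(1-a')(1-b')$.

(ii) Write $\Delta+\frac12=\alpha(y)-\beta(x)$, where $\alpha\in\mathbb Z+\frac12$ and $\beta\in\mathbb Z$ lie in $[0,2^J]$ and $J=O(\log R)$. Consider the kernel $\cosh\lambda(\alpha-\beta)-\cosh(\lambda/2)$.

Fold both variables by $\xi\mapsto c-|\xi-c|$, where $c=2^{J-1}$. The kernel is unchanged when $\alpha$ and $\beta$ lie on the same side of $c$. Otherwise it decreases by $2\sinh(\lambda|\alpha-c|)\sinh(\lambda|\beta-c|)$. So the decrease has cost at most $2$.

After $J$ successive folds we have $\alpha=\frac12$ and $\beta\in\{0,1\}$, and the kernel is zero. The original kernel therefore has cost at most $2J$. Multiply it by $2e^{-\lambda(\Delta+3/2)}$ and add $e^{-\lambda(\Delta+2)}$. ∎

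### 5.3 Exponential lower bound

*Proof of Theorem 4.* Choose a power of two $\Lambda\in[64W^2,128W^2]$, and put
$$\lambda_t=2\Lambda^{S-t},\qquad u_t=-\lambda_t\ell_t,\qquad h_t=e^{u_t/2},\qquad\psi_t=h_t^2.$$
In this proof, $K\succeq K'$ means that $K-K'$ has cost $(nS\log W)^{O(1)}$. We will use polynomially many such relations. Each is built from Lemma 3 and the facts before it by sums and a bounded number of products, and each depends only on the refutation. Let $V$ be the sum of their spaces, so that $\dim V\le(nS\log W)^{O(1)}$.

It suffices to rule out $\dim V\le2^n$. Suppose this bound holds, and take $y$ and $\Phi$ from Theorem 1. For a kernel $K$, put $E(K)=\tilde E\big(\Phi(K(y,\cdot))\big)$. Then $E$ respects all our relations, $E(1)=1$, and $E(\mathrm{viol}_v(x_y))=0$.

We prove by induction that $E(\psi_t)\le4$ for all $t$. This is a contradiction, since $\psi_S=e^2$.

• *Axioms.* If $\ell_t$ is $1$ or a literal, then $\psi_t\preceq1$. If it comes from a clause at $v$, then $1+e^{\lambda_t}\mathrm{viol}_v(x_y)-\psi_t$ is nonnegative. For fixed $y$ it depends on at most six coordinates of $x$, so it is the square of a polynomial of degree at most $6$. In both cases $E(\psi_t)\le1$.

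• *Rounding.* Let $m(\lambda)=E(e^{-\lambda(\ell_t+1)})$. The induction hypothesis gives $m(\lambda_i)\le4e^{-\lambda_i/W}$. Lemma 3(ii) gives $m(\lambda)\le e^{-\lambda}+m(2\lambda)$ for $\lambda=\lambda_t,2\lambda_t,\dots,\lambda_i/2$. Hence
$$E(\psi_t)=e^{\lambda_t}m(\lambda_t)\le2+4e^{\lambda_t-\lambda_i/W}\le4.$$

• *Products.* Drop the index $t$ from $\lambda,u,h,\psi$, and let $H=1+\psi u$. Apply Lemma 3(i) to $-u$ and to $1-u$, and multiply by $\psi$. This gives the first two relations below. The third follows from $\psi u^2=uH-u$.
$$H\succeq0,\qquad\psi\preceq H+2,\qquad\psi u^2\preceq\lambda W(H+1).$$

For $i<t$, put $p_i=(2h_i/h+u+2/h)/\lambda_i$. Lemma 3(i), applied to $-u/2$ and to $(u_i-u)/2$, gives $p_i\succeq0$ and $\ell_i+p_i\succeq0$. Moreover,
$$\lambda_i\psi p_i=2h_ih+\psi u+2h\preceq\psi_i+3H+4,$$
$$\lambda_i^2\psi p_i^2=(2h_i+hu+2)^2\preceq12\psi_i+3\psi u^2+12.$$
Write $\xi=E(H)\ge0$. By induction, and since $\lambda_i\ge\Lambda\lambda$ and $\lambda W\ge4$,
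$$E(\psi p_i)\le\frac{8(1+\xi)}{\Lambda\lambda},\qquad E(\psi p_i^2)\le\frac{18W(1+\xi)}{\Lambda^2\lambda}. \tag{13}$$

Next we have $-\ell_i\ell_j\preceq W(p_i+p_j)+\frac12(p_i^2+p_j^2)$, because the difference of the two sides equals
$$(\ell_i+p_i)(\ell_j+p_j)+(W-\ell_i)p_j+(W-\ell_j)p_i+\tfrac12(p_i-p_j)^2.$$
Multiply by $\lambda c_{ij}\psi$ and sum over $i,j$. Since $\psi\sigma\succeq0$, (13) gives
$$\xi-1=-\lambda E(\psi\ell_t)\le W^2\Big(\frac{16}{\Lambda}+\frac{18}{\Lambda^2}\Big)(1+\xi)\le\frac{1+\xi}{3}.$$
So $\xi\le2$, and $E(\psi)\le\xi+2\le4$. ∎

## 6 Conclusion

For matrices of the form $f(x_y)$, a bound on $\dim V$ can take the place of the invariance used in [FSP15], and the reduction to sum-of-squares degree remains exact. This exactness is what yields lower bounds for monotone semidefinite programs with arbitrary real data.

**Smaller degrees.** Theorem 2 treats degree linear in $n$, and its constant $N$ is very large. We do not know whether, for $N$ polynomial in $n$, sum-of-squares degree $k$ always forces psd rank $N^{\Omega(k)}$.

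**Other functions and measures.** Our argument does not cover the perfect matching function. It would also be interesting to remove the dependence on $W$ from Theorem 4.

## Appendix A. Proof of Theorem A: factorization of monotone programs

(i) Let $K=\pi(\mathbf S^r_+\cap L)$ be of type (a). For $R>0$, consider the compact set
$$K'=\{a\in[0,1]^s:\ a\ge\pi(Y)\text{ for some }Y\in\mathbf S^r_+\cap L\text{ with }\operatorname{tr}Y\le R\}.$$
It has a psd lift of size $r+3s+1$, and it contains $F^{-1}(1)$ when $R$ is large.

For $p'\in F^{-1}(0)$, the function $\sum_ia_i(1-p'_i)$ is positive on $K'$. Indeed, a zero would give $\pi(Y)\le a\le p'$. By compactness, all these functions are at least some $\varepsilon\in(0,1]$ on $K'$.

An affine function that is nonnegative on a nonempty affine slice of the psd cone agrees on that slice with $\langle B,\cdot\rangle+c$, for some $B\succeq0$ and $c\ge0$. To see this, restrict to the range of a feasible matrix of maximum rank. Slater's condition then holds, and semidefinite duality applies.

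Apply this fact on the lift of $K'$ to each function $\sum_ia_i(1-p_i')-\varepsilon$, and evaluate at a fixed preimage of each $p\in F^{-1}(1)$. One more diagonal entry accounts for $c$. We obtain a psd factorization of $M_F-\varepsilon$ of size $r+3s+2$.

For type (b), replace $a\ge\pi(Y)$ by $a\le\pi(Y)$. Then $K'$ contains $F^{-1}(0)$, and the same argument applies to the functions $\sum_ip_i(1-a_i)$ with $p\in F^{-1}(1)$.

(ii) We have $\langle B(y),A(x)\rangle=\|B(y)^{1/2}A(x)^{1/2}\|_F^2$. Take $V$ to be the span of the entries of $x\mapsto A(x)^{1/2}$. ∎
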